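\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hreg}{hreg}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\lk}{lk}
\let\phi=\varphi

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\begin{document}

\title{Stanley decompositions of simplicial spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct PL spheres of dimension $d-1$ with $O(d)$ vertices whose Stanley--Reisner rings have Stanley depth $O(\sqrt d)$, the smallest order possible for a pure simplicial complex. We obtain the same order for Cohen--Macaulay edge ideals. We also show that the least Stanley depth of a multigraded module of depth $d$ with exponents at most $a$ has order $d^{1/(a+1)}$.
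\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $S=K[x_1,\ldots,x_n]$ is a polynomial ring over an arbitrary field $K$, and $S$-modules are finitely generated and $\ZZ^n$-graded. A {\em Stanley decomposition} of a module $M$ is a finite direct sum decomposition $M=\bigoplus_i m_iK[Z_i]$ of vector spaces, where $m_i$ is homogeneous, $Z_i$ is a set of variables and $m_iK[Z_i]$ is free over $K[Z_i]$. The largest possible value of $\min_i|Z_i|$ is the {\em Stanley depth} $\sdepth(M)$. Stanley \cite[Conjecture 5.1]{St} conjectured that $\sdepth(M)\geq\depth(M)$.

For the Stanley--Reisner ring $K[\Delta]$ of a Cohen--Macaulay complex, this inequality says that $\Delta$ is partitionable. This was shown by Herzog, Soleyman Jahan and Yassemi \cite{HSY}, who also proved the inequality for Gorenstein monomial quotients of codimension $3$. It holds for boundaries of simplicial polytopes, because these are shellable \cite{BM}. Soleyman Jahan \cite{So} showed that for squarefree modules Alexander duality turns Stanley's inequality into $\hreg(M)\leq\reg(M)$, where $\hreg(M)$ is the least possible value of the largest total degree of the $m_i$. He conjectured this second inequality for all modules.

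Duval, Goeckner, Klivans and Martin \cite{DGKM} refuted Stanley's conjecture, and hence its dual form, with a Stanley--Reisner ring of depth $4$ and Stanley depth $3$. A balanced counterexample was given in \cite{JV}. These examples do not tell us how much of the inequality survives. Katth\"an \cite{Ka} conjectured that a monomial quotient never loses more than one, and \cite[Question 4.1]{DGKM} asks whether simplicial balls lose anything at all. Here we determine, up to a constant factor, how much is lost for balls and spheres. It turns out that being a sphere guarantees no more than being pure.

Section 1 contains the positive part. We consider positively $a$-determined modules, such as $I$ and $S/I$ when the generators of the monomial ideal $I$ have all exponents at most $a$. For these we prove
\[
\sdepth(M)\geq\Big\lfloor \frac{1}{2a}\depth(M)^{1/(a+1)}\Big\rfloor,
\]
see Theorem \ref{lower}. For squarefree ideals a bound of order $\sqrt n$, with a better constant, is due to Fl{\o}ystad and Herzog \cite{FH}.

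In Section 2 we develop a method for bounding the Stanley depth from above. We start with a relative complex on six vertices from \cite[Remark 3.6]{DGKM}. Doolittle and Goeckner \cite{DG} observed that it is a difference of two $2$-fold acyclic complexes, and yet has no partition into intervals of rank $2$. We certify this by a linear inequality and pass to a simplicial complex $\Gamma$ with the same property. Then we substitute random monomial ideals for the vertices of $\Gamma$, in such a way that every new variable influences at least two vertices. A Stanley space with many variables is then spread evenly over intervals of $\Gamma$ of rank at least $2$, and the inequality rules out a decomposition into such spaces, see Proposition \ref{random}. This use of substitution was suggested by the lifting theorems of communication complexity, for instance \cite{GLMWZ}.

In Section 3 we carry out the substitution inside a triangulated ball and obtain our main result, Theorem \ref{sphere}. There is a constant $C$ such that for every $d$ some PL sphere $\Delta$ of dimension $d-1$ with at most $Cd$ vertices satisfies
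\[
\sdepth(K[\Delta])\leq C\sqrt d ,
\]
although $K[\Delta]$ is Gorenstein of depth $d$. The same bound is attained by balls. The order is optimal, since every pure complex of dimension $d-1$ has Stanley depth at least $\lfloor\sqrt{d/2}\rfloor$. As consequences, no skeleton of $\Delta$ of dimension at least $C\sqrt d$ is partitionable, and the Alexander dual ideal has a linear resolution and regularity at most $(1-1/C)n$, but $\hreg$ at least $n-C\sqrt n$, see Corollary \ref{dual}.

The last section gives two further applications. For every $a$ the exponent $1/(a+1)$ above is optimal, even for Cohen--Macaulay rings $S/I$, see Theorem \ref{exponents}. Moreover the order $\sqrt d$ is attained by Cohen--Macaulay rings defined by edge ideals, see Theorem \ref{flag}. The constants in all our upper bounds are very large, and we have not tried to reduce them.

\section{A lower bound for the Stanley depth}

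We write $[n]=\{1,\ldots,n\}$ and $|u|=\sum_iu_i$ for $u\in\NN^n$. Vectors are compared coordinatewise, and $\min(u,a)$ has the entries $\min(u_i,a)$. For sets $F\subset G$ the {\em interval} $[F,G]$ consists of all sets between its {\em bottom} $F$ and its {\em top} $G$. Its {\em rank} is $|G\setminus F|$. A simplicial complex on a set always contains $\emptyset$, but need not contain all singletons.

Let $A\subset X$ be simplicial complexes and $Q=X\setminus A$. The module $K[Q]=I_A/I_X$ is spanned by the monomials with support in $Q$. We have
\begin{equation}\label{partition}
\sdepth(K[Q])\geq k\iff
\begin{array}{l}
Q\text{ is a disjoint union of intervals}\\
\text{whose tops have at least $k$ elements,}
\end{array}
\end{equation}
compare \cite{HSY} and \cite[Theorem 3.4]{So}. Indeed, the squarefree monomials of $x^bK[Z]$, if there are any, form an interval whose top contains $Z$. Conversely, the monomials with support in $[F,G]$ span $\big(\prod_{i\in F}x_i\big)K[x_i: i\in G]$.

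The next definition is a special case of one of Miller \cite{Mi}.

\begin{Definition}
Let $a\geq1$. An $\NN^n$-graded $S$-module $M$ is {\em positively $a$-determined} if $x_i\colon M_u\to M_{u+\varepsilon_i}$ is bijective whenever $u_i\geq a$. Here $\varepsilon_i$ is the $i$-th unit vector.
\end{Definition}

For $a=1$ these are Yanagawa's squarefree modules \cite{Y}. After a shift, every module is positively $a$-determined for some $a$. Kernels and images of degree preserving maps between such modules are again positively $a$-determined.

For $u\in\{0,\ldots,a\}^n$ and $Z\subset[n]$ let $B(u,Z)$ be the set of all $w\in\{0,\ldots,a\}^n$ such that $w\geq u$ and $w_i=u_i$ for $i\notin Z$. Put $N(a,k)=2^aa!\,k^{a+1}$.

\begin{Lemma}\label{boxes}
Let $a\geq0$, $k\geq 1$ and $n\geq N(a,k)$. One can assign to each $u\in\{0,\ldots,a\}^n$ a $k$-subset $Z(u)\subset[n]$ so that the sets $B(u,Z(u))\setminus\{u\}$ are pairwise disjoint.
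\end{Lemma}

\begin{proof}
We may assume that $n=N(a,k)$, since further coordinates can be ignored. We use induction on $a$. For $a=0$ all the sets are empty. Let $a\geq1$ and $N=N(a-1,k)$. Then $n=2aNk$, and we divide $[n]$ into $2aN$ blocks of size $k$. Let $\sigma(u)$ be the set of blocks on which $u$ is not identically zero. By \cite{BEK} the sets of blocks can be partitioned into saturated chains, each of which has a member of size $aN$. So every set of fewer than $aN$ blocks has a successor in its chain.

Suppose that $|\sigma(u)|\geq N$, and let $\rho\subset\sigma(u)$ be the smallest member of the chain of $\sigma(u)$ with at least $N$ elements. Let $Y(u)$ consist of the first $N$ positions in the blocks of $\rho$ at which $u$ is nonzero, and put $t(u)=\sum_{i\in Y(u)}(u_i-1)$. If $|\sigma(u)|<N$, put $t(u)=0$. In both cases $t(u)\leq(a-1)N$. Set $h(u)=|\sigma(u)|+t(u)$.

If $h(u)<aN$, let $Z(u)$ be the block which is added to $\sigma(u)$ to obtain its successor. Consider $w\neq u$ in $B(u,Z(u))$. Then $\sigma(w)$ is this successor, so $w$ determines $Z(u)$ and hence $u$. Furthermore $h(w)\leq aN$. Indeed, if $|\sigma(u)|\geq N$, then $t(w)=t(u)$ and $h(w)=h(u)+1$. Otherwise $|\sigma(w)|\leq N$ and $t(w)\leq(a-1)N$.

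If $h(u)\geq aN$, then $|\sigma(u)|\geq N$. Let $Z(u)\subset Y(u)$ be the set assigned by induction to $(u_i-1)_{i\in Y(u)}$. Any $w\neq u$ in $B(u,Z(u))$ has the same support as $u$. Hence $Y(w)=Y(u)$, and $u$ is recovered from $w$ by the induction hypothesis. Here $h(w)>h(u)\geq aN$, so no $w$ occurs in both cases.
\end{proof}

As in \cite{FH}, we pass from ideals to modules by a filtration.

\begin{Theorem}\label{lower}
Let $M\neq0$ be positively $a$-determined. If $\dim S/\mathfrak p\geq 2^aa!\,k^{a+1}$ for all $\mathfrak p\in\Ass(M)$, then $\sdepth(M)\geq k$. In particular
\[
\sdepth(M)\geq\Big\lfloor \frac{1}{2a}\depth(M)^{1/(a+1)}\Big\rfloor .
\]
\end{Theorem}

\begin{proof}
First let $M$ be a monomial ideal, so that $n\geq N(a,k)$. Go through the $u\in\{0,\ldots,a\}^n$ with $x^u\in M$ in order of increasing $|u|$, and select $u$ unless it lies in $B(u',Z(u'))$ for some $u'$ selected before. By Lemma \ref{boxes} the sets $B(u,Z(u))$ of the selected vectors partition the vectors under consideration. Now $x^w\in M$ if and only if $x^{\min(w,a)}\in M$. The monomials $x^w$ with $\min(w,a)\in B(u,Z(u))$ span $x^uK[x_i: i\in Z(u)\text{ or }u_i=a]$. Hence $\sdepth(M)\geq k$.

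In general we use induction on the sum of the numbers $\dim_KM_w$ with $w\in\{0,\ldots,a\}^n$. Choose $\mathfrak p=(x_i:i\in F)\in\Ass(M)$ and a homogeneous element with annihilator $\mathfrak p$. Its degree is less than $a$ in the positions $i\in F$, and no monomial in $Z=\{x_i:i\notin F\}$ kills it. Therefore $M_u\neq0$ for some $u$ with $u_i<a$ for $i\in F$ and $u_i=a$ for $i\notin F$. Let $\psi$ be a nonzero linear form on $M_u$. We define
\[
\pi\colon M\to S/(x_i^{u_i+1}:i\in F)
\]
on $y\in M_w$ as follows. If $w_i>u_i$ for some $i\in F$, then $\pi(y)=0$. Otherwise choose $z\geq u,w$ which agrees with $u$ on $F$. There is a unique $y'\in M_u$ with $x^{z-u}y'=x^{z-w}y$, and it does not depend on $z$. Put $\pi(y)=\psi(y')x^w$.

The map $\pi$ is $S$-linear and nonzero in degree $u$. As a $K[Z]$-module its image is a finite direct sum of shifts of positively $a$-determined ideals of $K[Z]$. By the first case the image has Stanley depth at least $k$. Since $\Ass(\Ker\pi)\subset\Ass(M)$, the induction hypothesis applies to $\Ker\pi$, unless this module is zero. Lifting a Stanley decomposition of the image and adding one of the kernel gives $\sdepth(M)\geq k$.

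The last assertion follows since $2^aa!\leq(2a)^{a+1}$ and $\depth(M)\leq\dim S/\mathfrak p$ for $\mathfrak p\in\Ass(M)$, see \cite[Proposition 1.2.13]{BH}.
\end{proof}

\section{Weights and random substitutions}

All our examples come from a single finite complex, which has the following two properties.

\begin{Definition}
Let $E$ be a finite set.
\begin{enumerate}
\item[(a)] A simplicial complex $\Gamma$ on $E$ is a {\em double cone} with apex $P$ if $P\subset E$, $|P|=2$, and $F\cup P\in\Gamma$ for all $F\in\Gamma$. The {\em admissible} complexes form the smallest class which contains the double cones, and which contains $\Gamma_1\cup\Gamma_2$ whenever it contains $\Gamma_1$, $\Gamma_2$ and $\Gamma_1\cap\Gamma_2$.
\item[(b)] A {\em weight} for a family $\Gamma\subset2^E$ is a function $\phi\colon2^E\to\{-1,0,1,2,3\}$ which vanishes outside $\Gamma$, has nonnegative sum on every interval of rank $2$ contained in $\Gamma$, and has negative total sum.
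\end{enumerate}
\end{Definition}

An interval of rank at least $2$ is a disjoint union of intervals of rank $2$. So a weight has nonnegative sum on every such interval contained in $\Gamma$.

In \cite[Theorem 3.1]{DGKM} many copies of a complex are glued along an induced subcomplex. We need a version for arbitrary subcomplexes, and we obtain it from the secret sharing scheme of \cite{ISN}. Let $A\subset X$ be simplicial complexes and $Q=X\setminus A$. Let $G_1,\ldots,G_r$ be the facets of $A$, and let $p\geq1$. For $s\in[p]^r$ and a vertex $w$ of $X$ put
\[
w_s=\big(w,(s_i)_{i:\,w\notin G_i}\big),\qquad F_s=\{w_s:w\in F\}\quad\text{for }F\in X.
\]
This gives copies $X_s$, $A_s$, $Q_s$ of $X$, $A$, $Q$. Set $\widetilde X=\bigcup_sX_s$ and $\widetilde A=\bigcup_sA_s$.

\begin{Lemma}\label{copies}
{\em (a)} The complex $\widetilde X$ is the disjoint union of $\widetilde A$ and the $p^r$ families $Q_s$, and $|\widetilde A|\leq p^{r-1}|A|$. A face of $\widetilde X$ containing a member of $Q_s$ belongs to $Q_s$.

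{\em (b)} If $X$ is a flag complex, then so is $\widetilde X$.
\end{Lemma}

\begin{proof}
(a) The set $F_s$ records exactly $F$ and those $s_i$ for which $F\not\subset G_i$. For $F\in Q$ these are all the $s_i$, and for $F\in A$ at least one is missing. If $F\in Q$ and $F_s\subset F'_{s'}$, then $F\subset F'$ and $F_s=F_{s'}$. Hence $F'\in Q$ and $s=s'$.

(b) Pairwise adjacent vertices of $\widetilde X$ lie over the distinct vertices of a face of $X$. Their partial vectors agree wherever two of them are defined, so they extend to a common $s$.
\end{proof}

\begin{Proposition}\label{gadget}
There is an admissible simplicial complex $\Gamma$ on a finite set $E$, with $E\notin\Gamma$, which has a weight.
\end{Proposition}

\begin{proof}
We take the example of \cite[Remark 3.6]{DGKM}, with the labelling of \cite{DG}:
\[
\Sigma=\langle2345,1234,1235,2456,3456\rangle,\qquad
\Upsilon=\langle125,124,246,346\rangle,\qquad \Psi=\Sigma\setminus\Upsilon .
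\]
In the given order, the facets of $\Sigma$ meet the union of their predecessors in $\langle234\rangle$, $\langle123,235\rangle$, $\langle245\rangle$ and $\langle345,456\rangle$. For $\Upsilon$ we get $\langle12\rangle$, $\langle24\rangle$ and $\langle46\rangle$. These are double cones, so $\Sigma$ and $\Upsilon$ are admissible.

Define $\phi_0$ on $\Psi$ to be $-1$ on $23$, $134$, $135$, to be $1$ on $123$, $235$, and to be $0$ elsewhere. The minimal members of $\Psi$ are the edges $13,23,35,45,56$. Thus the intervals of rank $2$ in $\Psi$ which contain a negative face are
\[
[23,1234],\ [23,1235],\ [23,2345],\ [13,1234],\ [13,1235],\ [35,1235].
\]
Each contains exactly one negative face and at least one positive face.

Apply Lemma \ref{copies} to $\Upsilon\subset\Sigma$ with $r=4$ and $p=61$. Let $\Gamma_0$ be the join of $\widetilde\Upsilon$ with an edge on two new vertices. Put $\Gamma=\Gamma_0\cup\bigcup_s\Sigma_s$, and let $E$ be its vertex set. When the $\Sigma_s$ are added one at a time, each is attached along $\Upsilon_s$. Hence $\Gamma$ is admissible, and clearly $E\notin\Gamma$.

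Let $\phi$ be $\phi_0$ on each $\Psi_s$, $3$ on $\widetilde\Upsilon$, and $0$ elsewhere. An interval of rank $2$ in $\Gamma$ which contains a negative face has its top in some $\Psi_s$. Either it lies in $\Psi_s$, or its bottom lies in $\widetilde\Upsilon$. In both cases its sum is nonnegative. Since $|\Upsilon|=20$, the total sum is at most $-p^4+60p^3<0$.
\end{proof}

We next describe the substitution. Fix $a\geq1$, finite sets $E$ and $V$, and for each $v\in V$ a {\em label} $\ell(v)\subset E$. We assume that every label has at least two elements and that the labels cover $E$. Let $q$ be a large integer. We use variables $x_{v,j}$ with $v\in V$ and $j\in[q]$, and regard exponent vectors as matrices with rows $v$ and columns $j$.

Let $\cM$ be the set of $u\in\NN^{V\times[q]}$ with at most one entry $\geq a$ in each column. Put
\[
\lambda=\lceil q^{1/(a+1)}\rceil,\qquad n_i=\lambda^{a+1-i}\quad(1\leq i\leq a),\qquad n_0=q-n_1-\cdots-n_a .
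\]
Then $n_a=\lambda$, and $n_i\leq\lambda n_{i+1}$ for $0\leq i<a$. Let $\Omega$ be the set of $u\in\cM$ in which every row has exactly $n_i$ entries equal to $i$, for $i=0,\ldots,a$. It is nonempty for large $q$.

For $u\in\cM$ and $e\in E$ let $u(e)\in\NN^q$ be the sum of those rows $v$ of $\min(u,a)$ for which $e\in\ell(v)$. On $\Omega$ the number $|u(e)|$ has a constant value $L_e>0$. Given sets $\cA_e\subset\{w\in\NN^q:|w|=L_e\}$, we define
\begin{equation}\label{g}
g(u)=\{e\in E:\ |u(e)|>L_e\ \text{ or }\ u(e)\in\cA_e\}.
\end{equation}
Then $g(0)=\emptyset$, and $u\leq u'$ implies $g(u)\subset g(u')$.

\begin{Proposition}\label{random}
Let $\Gamma\subset2^E$ be a family which has a weight. There is a constant $c$, independent of $q$, such that for all large $q$ the sets $\cA_e$ can be chosen with the following property. Whenever $\{u\in\cM:g(u)\in\Gamma\}$ is written as a disjoint union of sets $b+\NN^Z$ with $Z\subset V\times[q]$, one of them has $|Z|\leq c\lambda$.
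\end{Proposition}

\begin{proof}
Let $\phi$ be a weight for $\Gamma$, and put
\[
\eta=2^{-|E|-3},\qquad \kappa=|V|a(a+2)/\eta,\qquad c=|V|(a\kappa+1).
\]
Take $u\in\Omega$, a row $v$, a number $i<a$, and a set $J$ of columns in which row $v$ of $u$ has entries $i$ or $i+1$. The matrices obtained from $u$ by permuting these entries form a set $D$, which we call an {\em orbit} if $D\subset\Omega$. The orbit is {\em large} if at least $\lambda$ of the permuted entries equal $i$ and at least $a+2$ equal $i+1$. Then
\[
|D|\geq\binom{\lambda+a+2}{a+2}\geq\frac{\lambda q}{(a+2)!}.
\]
The number of orbits is at most $|\Omega|\,|V|\,a\,2^q=2^{O(q)}$.

We claim that the $\cA_e$ can be chosen so that
\begin{enumerate}
\item[(i)] $\sum_{u\in\Omega}\phi(g(u))\leq-4\eta|\Omega|$;
\item[(ii)] $\sum_{u\in D}\phi(g(u))\geq-\eta|D|$ for every large orbit $D$ with $g(D)\subset\Gamma$.
\end{enumerate}
Put each $w\in\NN^q$ with $|w|=L_e$ into $\cA_e$ with probability $1/2$, independently for all $e$ and $w$. For $u\in\Omega$ the set $g(u)$ is uniformly distributed on $2^E$. So the average of $\phi\circ g$ on $\Omega$ has expectation at most $-2^{-|E|}=-8\eta$. Since this average is always at least $-1$, condition (i) holds with probability at least $4\eta$.

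Let $D$ be a large orbit in row $v$. As $u$ runs through $D$, the vectors $u(e)$ are all equal if $e\notin\ell(v)$, and pairwise distinct if $e\in\ell(v)$. Condition on the $\cA_e$ with $e\notin\ell(v)$. Then the sets $g(u)$, $u\in D$, are independent and uniformly distributed on an interval $H$ of rank $|\ell(v)|\geq2$. The probability that $g(D)\neq H$ is at most $2^{|E|}(1-2^{-|E|})^{|D|}$. By Hoeffding's inequality \cite{Ho}, the average of $\phi\circ g$ on $D$ falls more than $\eta$ below the average of $\phi$ on $H$ with probability at most $\exp(-\eta^2|D|/8)$. If neither event occurs and $g(D)\subset\Gamma$, then $H\subset\Gamma$, and the inequality in (ii) holds. Since $|D|\geq\lambda q/(a+2)!$, the sum of these probabilities over all large orbits tends to $0$ as $q\to\infty$. This proves the claim.

Now suppose that there is a decomposition in which $|Z|>c\lambda$ for all parts. Let $\Lambda=b+\NN^Z$ be a part which meets $\Omega$. For given $v$ and $i$, the number of positions of $Z$ in row $v$ at which $u$ has entry $i$ is the same for all $u\in\Lambda\cap\Omega$. For $i=a$ it is at most $\lambda$. Hence it is at least $\kappa\lambda$ for some pair $(v,i)$ with $i<a$, and we assign one such pair to $\Lambda$. For $u\in\Lambda\cap\Omega$ put
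\[
J(u)=\{j:\ (v,j)\in Z,\ b_{v,j}\leq i,\ u_{v,j}\in\{i,i+1\}\}.
\]
Permuting the entries of row $v$ in these columns leads to matrices in $\Lambda\cap\Omega$ with the same set $J(u)$. In this way $\Lambda\cap\Omega$ is partitioned into orbits. Call $u$ {\em exceptional} if its orbit is not large. In that case at most $a+1$ of the permuted entries equal $i+1$.

We bound the number of exceptional matrices by comparing two adjacent degrees, as is done for squarefree Veronese ideals in \cite{KSSY}. Fix $(v,i)$. Let $\Omega'\subset\cM$ be defined like $\Omega$, except that row $v$ has $n_i-1$ entries $i$ and $n_{i+1}+1$ entries $i+1$. Count the pairs $u\leq u'$ with $u\in\Omega$ and $u'\in\Omega'$. This gives $(n_{i+1}+1)|\Omega'|\leq n_i|\Omega|$, so $|\Omega'|\leq\lambda|\Omega|$.

Let $u$ be exceptional in a part $\Lambda$ with assigned pair $(v,i)$. By raising one entry $i$ in row $v$ we obtain at least $\kappa\lambda$ matrices $u'\in\Lambda\cap\Omega'$. Each $u'$ lies in only one part, and therefore arises from at most $a+2$ exceptional matrices $u$. So the pair $(v,i)$ accounts for at most $(a+2)|\Omega|/\kappa$ exceptional matrices, and altogether there are at most $\eta|\Omega|$.

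The set $\{u\in\Omega:g(u)\in\Gamma\}$ is thus a disjoint union of large orbits and at most $\eta|\Omega|$ further matrices. By (ii) and $\phi\geq-1$ we get $\sum_{u\in\Omega}\phi(g(u))\geq-2\eta|\Omega|$. This contradicts (i).
\end{proof}

\section{Stanley decompositions of balls and spheres}

A simplicial complex is a {\em PL ball} or a {\em PL sphere} if it is piecewise linearly homeomorphic to a simplex or to the boundary of a simplex. In this section all balls and spheres are PL. Links in balls and spheres are balls or spheres, and the join of a ball with a ball or a sphere is a ball. We also use the following facts, see \cite[Chapters 3, 5 and 6]{RS}.
\begin{enumerate}
\item[(PL1)] If two $N$-balls inside a PL $N$-manifold intersect in an $(N-1)$-ball, then their union is a ball.
\item[(PL2)] Let $W$ be a compact contractible PL manifold of dimension $N\geq6$ which collapses to a subcomplex $W_0$ of dimension at most $N-3$. Then $W$ is a ball.
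\end{enumerate}
To see (PL2), attach a collar, so that $W$ becomes a regular neighbourhood of $W_0$. Then $\partial W$ is homotopy equivalent to $W\setminus W_0$, which is simply connected by general position. Now remove an open ball from the interior and apply the $h$-cobordism theorem.

Let $\Gamma$ and $E$ be as in Proposition \ref{gadget}. Let $\cP$ be the set of $2$-element subsets of $E$, and $m=|\cP|$. Consider the $(m-1)$-ball
\[
\{t\in[0,2]^{\cP}:\ t_P=0\text{ for some }P\in\cP\},
\]
and let $V$ be the set of its lattice points. The standard triangulation of the unit cubes restricts to a triangulation $X_0$ of this ball. A subset of $V$ is a face of $X_0$ if and only if the difference of any two of its members is, up to sign, a $0/1$-vector. For a point $t$ and a vertex $v$ put
\[
T(t)=\{P\in\cP:t_P<1\},\qquad \ell(v)=\bigcup_{P\in T(v)}P .
\]
Every label has at least two elements, and $\ell(0)=E$. If $t$ lies in the relative interior of a face $\sigma$, then $T(t)=\bigcup_{v\in\sigma}T(v)$.

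We take $a=1$ and $q$ large, and choose the sets $\cA_e$ by Proposition \ref{random}. Note that $\lambda=\lceil\sqrt q\rceil$ and $L_e\leq|V|\lambda$. Let $X$ be the join of $q$ copies of $X_0$. It is a ball of dimension $mq-1$ on the vertex set $V\times[q]$. For $U\in X$ let $U(e)\in\{0,1\}^q$ indicate the columns $j$ in which $U$ has a vertex $(v,j)$ with $e\in\ell(v)$. Define $g(U)$ by formula (\ref{g}). This map preserves inclusions, and on faces with at most one vertex in each column it agrees with the map of Section 2. For a simplicial complex $\Gamma'$ on $E$ we obtain the subcomplex
\[
Y(\Gamma')=\{U\in X:g(U)\in\Gamma'\}.
\]
The operation $Y$ commutes with unions and intersections.

\begin{Lemma}\label{cone}
If $\Gamma'$ is a double cone, then $Y(\Gamma')$ is a ball of dimension $mq-1$.
\end{Lemma}

\begin{proof}
Let $P_0$ be an apex, and order $\cP$ so that $P_0$ comes first. We cut $X_0$ into pieces. For $T\subset\cP\setminus\{P_0\}$ and $P\in T\cup\{P_0\}$, the piece $(T,P)$ consists of the points $t$ with $T(t)\setminus\{P_0\}=T$ whose first zero coordinate is $t_P$. It is the product of the following factors:
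\begin{itemize}
\item $\{0\}$ in the coordinate $P$;
\item $(0,1)$ in the coordinates of $T$ before $P$, and $[0,1)$ in those after $P$;
\item $(0,2]$ in the coordinate $P_0$, if $P\neq P_0$;
\item $[1,2]$ in all other coordinates.
\end{itemize}
So the piece has the form $B\setminus B'$, where $B$ is a box of dimension $m-1$ and $B'$ is a union of facets of $B$. Both are subcomplexes of $X_0$. Order the pieces first by $|T|$ and then by $P$, breaking ties arbitrarily. Then $B'$ is covered by earlier pieces.

The first piece $(\emptyset,P_0)$ is a closed box. Every other piece has a half-open factor, so $B'$ contains exactly one of some two opposite facets of $B$. Such a union is an $(m-2)$-ball. Indeed, start with that facet and add the others one by one. Each is attached along a union of its own facets of the same kind, so (PL1) and induction on the dimension apply.

Assign each nonempty face of $X_0$ to the piece containing its relative interior, and the empty face to the first piece. The faces of $X$ then fall into classes, indexed by $q$-tuples of pieces $B_j\setminus B_j'$. On a class the vectors $U(e)$ with $e\notin P_0$ are constant, and hence so is $g(U)\setminus P_0$. Therefore $Y(\Gamma')$ is a union of classes. We add them in lexicographic order. The first is the class of the empty face, which is a join of boxes and so a ball.

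The closure of any later class is the $(mq-1)$-ball $B_1*\cdots*B_q$, and it is contained in $Y(\Gamma')$. It meets the union of the classes added before in
\[
\bigcup_j\, B_1*\cdots*B_j'*\cdots*B_q,
\]
where $j$ runs over the columns whose piece is not the first one. This is an $(mq-2)$-ball. For two such columns this follows from (PL1), because the balls $B_1'*B_2$ and $B_1*B_2'$ lie in the sphere $\partial(B_1*B_2)$ and intersect in $B_1'*B_2'$. The general case follows by induction. Hence, by (PL1) applied in $X$, the union remains a ball at every step.
\end{proof}

A union of two balls which intersect in a ball of the same dimension need not be a ball. So the passage from double cones to $\Gamma$ requires a further argument.

\begin{Proposition}\label{ball}
For large $q$ the complex $Y=Y(\Gamma)$ is a ball of dimension $mq-1$.
\end{Proposition}

\begin{proof}
Let $U\in Y$, $W=\lk_YU$ and $N=mq-|U|-1$. We show by descending induction on $|U|$ that $W$ is an $N$-ball or an $N$-sphere, and that it is a ball if $|g(U)|\leq1$. The case $U=\emptyset$ is the assertion.

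Suppose that $g(U)$ contains a pair $P$. Then $\Gamma'=\{F\subset E:F\cup P\in\Gamma\}$ is a double cone. A face of $X$ containing $U$ lies in $Y$ if and only if it lies in $Y(\Gamma')$. So $W$ is a link in $Y(\Gamma')$, and Lemma \ref{cone} applies.

Now let $|g(U)|\leq1$. Labels have at least two elements, so each column met by $U$ contributes to $U(e)$ for some $e\notin g(U)$. Therefore $U$ meets at most $|E||V|\lambda$ columns. In particular $N\geq6$ for large $q$. We verify the hypotheses of (PL2).

We first show that $\lk_{Y(\Gamma')}U$ is contractible for every admissible $\Gamma'$ with $g(U)\in\Gamma'$. The complex $\lk_XU$ is an $N$-ball, because $U$ misses a column. If $\Gamma'$ is a double cone, then $\lk_{Y(\Gamma')}U$ is an $N$-ball or an $N$-sphere inside this ball, and hence a ball. Next let $\Gamma'=\Gamma_1\cup\Gamma_2$, where the statement is known for $\Gamma_1$, $\Gamma_2$ and $\Gamma_1\cap\Gamma_2$. If $g(U)$ lies in only one $\Gamma_i$, the link equals the link in $Y(\Gamma_i)$. Otherwise it is the union of two contractible complexes with contractible intersection. Thus $W$ is contractible. By the induction hypothesis its vertex links are balls or spheres of dimension $N-1$, so $W$ is a PL $N$-manifold.

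It remains to collapse $W$. For $v\in V$ put $\bar v=\min(v,1)$. Then $v-\bar v$ is a $0/1$-vector and $\ell(\bar v)=\ell(v)$. In each column $j$ missed by $U$ we delete from $W$ the vertices $(v,j)$ with $v\neq\bar v$, in order of increasing $|v|$. Consider the moment when $(v,j)$ is deleted, and let $(w,j)$ be a remaining neighbour. If $w\geq v$, then $w-\bar v$ is a $0/1$-vector, because $w$ agrees with $v$ wherever $v$ equals $2$. If $w\leq v$, then $|w|<|v|$, so $w=\bar w$. Hence $w\leq\bar v\leq v$, and $\bar v-w$ is a $0/1$-vector. So $(\bar v,j)$ can be added to every remaining face which contains $(v,j)$, and this does not change the value of $g$. The link of $(v,j)$ is therefore a cone, and its deletion is a collapse.

Let $W_0$ be the resulting complex. In a column missed by $U$, a face of $W_0$ is a chain of $0/1$-vectors different from $(1,\ldots,1)$. Such a chain has at most $m-1$ members unless it contains the vertex $0$. Since $\ell(0)=E$ and $E\notin\Gamma$, a face of $Y$ contains the vertex $0$ in at most $|V|\lambda$ columns. Hence
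\[
N-\dim W_0\geq q-|E||V|\lambda-|V|\lambda\geq3
\]
for large $q$, and $W$ is a ball by (PL2).
\end{proof}

We can now prove our main result.

\begin{Theorem}\label{sphere}
There is a constant $C$ such that for every $d\geq1$ there exist a PL sphere and a PL ball of dimension $d-1$, each with at most $Cd$ vertices, whose Stanley--Reisner rings have Stanley depth at most $C\sqrt d$ over every field. On the other hand, $\sdepth(K[\Delta])\geq\lfloor\sqrt{d/2}\rfloor$ for every pure simplicial complex $\Delta$ of dimension $d-1$.
\end{Theorem}

\begin{proof}
The lower bound is Theorem \ref{lower} with $a=1$. For the construction we may assume that $d$ is large, since the remaining $d$ are covered by enlarging $C$. Let $q=\lfloor d/m\rfloor$. Let $Y^+$ be the join of $Y$ with a simplex on $d-mq$ new vertices, and let $\Delta$ be the union of $Y^+$ and a cone over $\partial Y^+$. By Proposition \ref{ball} these are a ball and a sphere of dimension $d-1$, with at most $|V|q+m$ vertices.

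Suppose that $K[Y^+]$ or $K[\Delta]$ has Stanley depth $k$. We obtain $Y$ from either complex by deleting at most $m$ vertices. So by (\ref{partition}) the complex $Y$ is a disjoint union of intervals $[F,G]$ with $|G|\geq k-m$.

Let $Y^\circ$ consist of the faces of $Y$ with at most one vertex in each column. If $[F,G]$ meets $Y^\circ$, then $F\in Y^\circ$. The members of $[F,G]\cap Y^\circ$ arise from $F$ by adding at most one vertex of $G$ in each column missed by $F$. If $w_1,\ldots,w_s$ are the vertices of $G$ in such a column and $s\geq 1$, the choices there form the intervals $[\emptyset,\{w_1\}]$ and $[\{w_i\},\{w_i\}]$ for $i\geq2$. Taking products, we partition $[F,G]\cap Y^\circ$ into intervals whose tops meet every column met by $G$. A face has at most $m$ vertices in a column, so these tops have at least $|G|/m$ elements. Hence $\sdepth(K[Y^\circ])\geq(k-m)/m$.

The exponent vectors of the monomials of $K[Y^\circ]$ are exactly the $u\in\cM$ with $g(u)\in\Gamma$. Proposition \ref{random} therefore gives $(k-m)/m\leq c\lceil\sqrt q\rceil$, and the theorem follows.
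\end{proof}

Recall that the Alexander dual of a complex $\Delta$ on $[n]$ is $\Delta^\vee=\{F:[n]\setminus F\notin\Delta\}$. Part (b) below measures the failure of \cite[Conjecture 3.10]{So} for the duals of spheres.

\begin{Corollary}\label{dual}
Let $\Delta$ be a sphere as in Theorem \ref{sphere}, and $n$ its number of vertices.
\begin{enumerate}
\item[(a)] For $C\sqrt d\leq k\leq d-1$ the $k$-dimensional skeleton of $\Delta$ is not partitionable.
\item[(b)] The ideal $I_{\Delta^\vee}$ has a linear resolution, and
\[
\reg(I_{\Delta^\vee})\leq(1-1/C)\,n,\qquad \hreg(I_{\Delta^\vee})\geq n-C\sqrt n .
\]
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) Suppose that the skeleton is partitioned into intervals whose tops are its facets. Adding each larger face as an interval of rank $0$ gives $\sdepth(K[\Delta])\geq k+1$, a contradiction.

(b) Since $\Delta$ is Cohen--Macaulay, $I_{\Delta^\vee}$ has a linear resolution by \cite{ER}. Its regularity is the degree $n-d$ of its generators, and $d\geq n/C$. A Stanley decomposition of $I_{\Delta^\vee}$ with generators of degree at most $h$ partitions its squarefree monomials into intervals whose bottoms have at most $h$ elements. Passing to complements, as in \cite[Theorem 3.7]{So}, we get $\sdepth(K[\Delta])\geq n-h$.
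\end{proof}

\section{Higher exponents and edge ideals}

We return to the setting of Section 2 with arbitrary $a$. Let $\Gamma$ and $E$ be as in Proposition \ref{gadget}. This time we take $V=\cP$ and $\ell(P)=P$, and $S$ is the polynomial ring in the variables $x_{P,j}$.

Let $N$ be a squarefree module over $K[y_e:e\in E]$, and write $N_F$ for its component in the squarefree degree $F\subset E$. We define
\[
g^*N=\bigoplus_{u\in\cM}N_{g(u)},
\]
with $N_{g(u)}$ placed in degree $u$. For $u\leq u'$ in $\cM$ the monomial $x^{u'-u}$ acts by the multiplication map $N_{g(u)}\to N_{g(u')}$. This is a positively $a$-determined $S$-module, and $g^*$ is an exact functor. By the definition of $\cM$ we have $\dim g^*N\leq q$.

We apply $g^*$ to $K[\Gamma]$ and to its Alexander dual $K[\Gamma]^\vee=I_{\Gamma^\vee}$. The latter is spanned by the monomials with support in $\Gamma^c=\{E\setminus F:F\in\Gamma\}$.

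\begin{Lemma}\label{CM}
The modules $g^*K[\Gamma]$ and $g^*(K[\Gamma]^\vee)$ have depth at least $q$.
\end{Lemma}

\begin{proof}
For $G\subset E$ let $C_G(N)$ be the complex $\bigoplus_{F\supset G}N_F$ whose differential is formed from the maps $y_e\colon N_F\to N_{F\cup\{e\}}$, $e\notin F$, with the usual signs. In analogy with \cite{St2}, call $N$ {\em $2$-fold acyclic} if $C_G(N)$ is exact whenever $|G|\leq1$. If two terms of a short exact sequence have this property, so does the third.

Let $\Gamma'$ be a double cone with apex $P$, and let $N$ be $K[\Gamma']$ or $K[\Gamma']^\vee$. For $|G|\leq1$ choose $e\in P\setminus G$. Then $C_G(N)$ is the mapping cone of an isomorphism given by $y_e$. So $N$ is $2$-fold acyclic. Alexander duality is exact \cite{Ro}. Hence the sequences
\[
0\to K[\Gamma_1\cup\Gamma_2]\to K[\Gamma_1]\oplus K[\Gamma_2]\to K[\Gamma_1\cap\Gamma_2]\to0
\]
show that $K[\Gamma]$ and $K[\Gamma]^\vee$ are $2$-fold acyclic. We prove that $\depth(g^*N)\geq q$ for every $2$-fold acyclic $N$, where $\depth(0)=\infty$.

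First let $N=K[2^G]$ with $|G|\geq2$, and choose a pair $P\subset G$. For $u\in\cM$ the condition $g(u)\subset G$ does not involve row $P$. Sort the monomials of $g^*N$ according to the other rows of $\min(u,a)$. This gives a filtration whose factors are shifted tensor products of $q$ rings, one for each column. The ring for column $j$ is $K[x_{v,j},x_{P,j}]/(x_{P,j}^a)$ if some row $v\neq P$ has entry $a$ there, and $K[x_{P,j}]$ otherwise. These rings are Cohen--Macaulay of dimension $1$, so $\depth(g^*N)\geq q$.

For a general $N\neq0$ we use induction on the largest size $s$ of a set $F$ with $N_F\neq0$. The multiplication maps $N_F\to N_G$ define a homomorphism
\[
N\to N'=\bigoplus_{|G|\geq2}N_G\otimes_KK[2^G].
\]
It is injective. This is clear in the degrees $F$ with $|F|\geq2$. For $|F|=1$, and then for $F=\emptyset$, it follows because exactness of $C_F(N)$ makes $N_F\to\bigoplus_{e\notin F}N_{F\cup\{e\}}$ injective. In particular $s\geq2$, and the homomorphism is bijective in the degrees $F$ with $|F|\geq s$. Thus the induction hypothesis applies to the $2$-fold acyclic module $N'/N$. The depth lemma for $0\to g^*N\to g^*N'\to g^*(N'/N)\to0$ completes the proof.
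\end{proof}

\begin{Theorem}\label{exponents}
For every $a\geq1$ there is a constant $C_a$ with the following property. For every $d\geq1$ there is a monomial ideal $I$ in at most $C_ad$ variables, generated by monomials with exponents at most $a$, such that $S/I$ is Cohen--Macaulay of dimension $d$ and
\[
\sdepth(S/I)\leq C_a\,d^{1/(a+1)}.
\]
Consequently, for fixed $a$ the least Stanley depth of a positively $a$-determined module of depth $d$ has order $d^{1/(a+1)}$.
\end{Theorem}

\begin{proof}
We may assume that $d$ is large. Take $q=d$ and choose the $\cA_e$ by Proposition \ref{random}. Then $g^*K[\Gamma]=S/I$, where the monomials outside $I$ are the $x^u$ with $u\in\cM$ and $g(u)\in\Gamma$. This condition depends only on $\min(u,a)$, so the generators of $I$ have exponents at most $a$. Now apply Lemma \ref{CM}, Proposition \ref{random} and Theorem \ref{lower}.
\end{proof}

The ideals constructed so far have generators of high degree. By using the Alexander dual of $K[\Gamma]$ we can reduce all degrees to $2$, at the cost of many more variables. The last step of the construction is a variant of the clique-whiskering of \cite{CN}. Recall that a complex of dimension $d-1$ is {\em balanced} if its graph has a proper colouring with $d$ colours.

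\begin{Theorem}\label{flag}
There is a constant $C$ such that for every $d\geq1$ there is a balanced Cohen--Macaulay complex $\Delta$ of dimension $d-1$ for which $I_\Delta$ is the edge ideal of a graph and $\sdepth(K[\Delta])\leq C\sqrt d$.
\end{Theorem}

\begin{proof}
Let $a=1$ and let $q=d$ be large. If $\phi$ is a weight for $\Gamma$, then $F\mapsto\phi(E\setminus F)$ is a weight for $\Gamma^c$. Choose the $\cA_e$ by Proposition \ref{random} for the family $\Gamma^c$. Let $X$ now be the flag complex of all subsets of $\cP\times[d]$ with at most one vertex in each column, and colour the vertices by their columns. Put $Q=\{U\in X:g(U)\in\Gamma^c\}$. Then $A=X\setminus Q$ is a subcomplex, and $K[Q]=g^*(K[\Gamma]^\vee)$. This module has depth at least $d$ and Stanley depth at most $c\lambda$.

Form $\widetilde A\subset\widetilde X$ as in Lemma \ref{copies}, with $p>|A|$, keeping the colours. For each $G\in\widetilde A$ and $j\in[d]$ take a new vertex $z_{G,j}$ of colour $j$. Let $\Delta$ consist of $\widetilde X$ and of all sets $F\cup H$ without repeated colours, where $F\in\widetilde A$ and $H$ is a set of vertices $z_{G,j}$ with $F\subset G$.

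The complex $\Delta$ is flag. Indeed, consider a set of pairwise adjacent vertices. If it has no new vertex, it is a face by Lemma \ref{copies}(b). Otherwise its old vertices lie in $G$ for each of its new vertices $z_{G,j}$, and again it is a face.

The sum $\bigoplus_sK[Q_s]$ is an ideal of $K[\Delta]$. The quotient by it has a filtration with one factor for each $F\in\widetilde A$. Up to a shift, this factor is a polynomial ring in $|F|$ variables over the Stanley--Reisner ring of a join of $d-|F|$ nonempty sets of points. So it has depth $d$. Hence $\depth(K[\Delta])\geq d$. As no face has more than $d$ vertices, $\Delta$ is balanced and Cohen--Macaulay of dimension $d-1$.

Finally, consider a partition of $\Delta$ into intervals. An interval which meets $Q_s$ has its top in $Q_s$ and its bottom in $Q_s\cup\widetilde A$. At most $|\widetilde A|<p^r$ intervals have their bottom in $\widetilde A$. So some $Q_s$ meets none of them, and is itself a union of intervals of the partition. By (\ref{partition}) we get $\sdepth(K[\Delta])\leq\sdepth(K[Q])\leq c\lambda$.
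\end{proof}

We have not been able to obtain the conclusions of Theorems \ref{sphere} and \ref{flag} for one and the same complex. This leaves the following problem.

\begin{Question}
Is there a constant $\delta>0$ such that $\sdepth(K[\Delta])\geq\delta d$ for every flag sphere $\Delta$ of dimension $d-1$?
\end{Question}

\end{document}
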